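\documentclass[12pt]{article}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}

\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\ii}{\mathrm i}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Optimal $\ell_p$ Sections for Subspaces of $L_p$\\ with Maximal Euclidean Distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \textit{Euclidean distance} of an $n$-dimensional normed space is its Banach--Mazur distance to $\ell_2^n$. For a subspace of $L_p$ with $1<p<2$, it is at most $n^{1/p-1/2}$. We prove that a subspace attaining this bound up to a constant factor contains a well-complemented copy of $\ell_p^k$ with
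\[
  k\ge c\,n^{p/(3p-2)},
\]
and that the exponent cannot be increased, even if the bound is attained up to a factor $1-o(1)$. In particular, $k$ need not be proportional to $n$. This answers a 1982 question of Johnson and Schechtman in the negative.
\end{abstract}

\section{Introduction}

A theorem of Lewis~\cite{Lewis} states that every $n$-dimensional subspace $X$ of $L_p$, $1\le p<2$, satisfies
\[
  d(X,\ell_2^n)\le n^{1/p-1/2},
\]
where $d$ is the Banach--Mazur distance. Equality holds only if $X$ is isometric to $\ell_p^n$; see~\cite{BT} and~\cite[Proposition~5.7]{AFJS}. In 1982, Johnson and Schechtman~\cite{JS} asked whether this has an isomorphic version: if $d(X,\ell_2^n)\ge\alpha n^{1/p-1/2}$ for a constant $\alpha>0$, must $X$ have a subspace of dimension $k$ proportional to $n$ that is well isomorphic to $\ell_p^k$? They proved that it does for $p=1$. The case $1<p<2$ is restated as open by Schechtman, Tomczak-Jaegermann and Vershynin~\cite[Section~1]{STV}. We show that the answer is negative for every such $p$, and we find the correct power of $n$.

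\begin{theorem}\label{thm:main}
Let $1<p<2$.
\begin{enumerate}
\item[(a)] For every $\eps>0$ there is $\delta>0$ such that, for all large $n$, some $n$-dimensional subspace $X\subset L_p$ satisfies
\[
  d(X,\ell_2^n)\ge(1-n^{-\delta})\,n^{1/p-1/2},
\]
while every $k$-dimensional subspace $E\subseteq X$ with $d(E,\ell_p^k)\le n^\delta$ has
\[
  k\le n^{\frac{p}{3p-2}+\eps}.
\]
\item[(b)] For every $\alpha>0$ there is $C=C(p,\alpha)$ such that every $n$-dimensional subspace $X\subset L_p$ with $d(X,\ell_2^n)\ge\alpha n^{1/p-1/2}$ has a subspace $E$ of dimension
\[
  k\ge C^{-1}n^{\frac{p}{3p-2}}
\]
with $d(E,\ell_p^k)\le C$. Moreover, $E$ is the range of a projection on $L_p$ of norm at most $C$.
\end{enumerate}
\end{theorem}

Earlier work pointed towards a positive answer. Bourgain and Tzafriri~\cite{BT} obtained one under the extra assumption that $X$ is well complemented in $L_p$. Without that assumption, it is shown in~\cite{STV} that a \textit{quotient} of a subspace of $X$ is well isomorphic to $\ell_p^k$ with $k$ almost proportional to $n$. Part (a) shows that taking a quotient there is necessary. The exponent $p/(3p-2)$ tends to $1$ as $p\to1$, in line with~\cite{JS}, but it tends to $1/2$ as $p\to2$.

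The difference between $p=1$ and $p>1$ comes from a single step. Maximal Euclidean distance provides proportionally many unit vectors $f_i\in X$ that keep a constant part of their norm on disjoint sets. By restricted invertibility, these would yield a large copy of $\ell_p^k$ if they also satisfied the \textit{upper estimate}
\[
  \Big\|\sum_i a_if_i\Big\|_p\le C\|a\|_p .
\]
For $p=1$ this is the triangle inequality. For $p>1$ it holds on average over the signs of the $a_i$, and one may hope to remove the bad directions by passing to a subspace of small codimension. In our example this cannot be done: there is a linear map of small rank that is large on every concentrated vector of $X$.

\subsection{Proof overview}

Section~2 collects facts about disjoint pieces and upper estimates. In Section~3, we construct an $L_p$ seminorm on $\R^N$ in which the coordinate vectors have norm one, but whose unit ball has a section of codimension at most $N^\eps$ and polynomially small $\ell_\infty$ radius. The proof uses harmonic measure on an ellipse, which collapses to a segment when $p=2$. In Section~4, we use hashing to pass from one coordinate to sets of $s$ coordinates. The new seminorm has coordinates of its own, so we sparsify it and repeat the construction a bounded number of times. In Section~5, we deduce that a copy of $\ell_p^k$ in the resulting space has $k\le n/s$ or $k\le s^{q/2}$, up to small powers of $n$, where $q=p/(p-1)$. Balancing the two bounds gives part (a). In Section~6, we prove part (b) using random sums of $s$ of the vectors $f_i$, corrected by a projection of rank $s$. The same two bounds appear there.

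Throughout, $1<p<2$ is fixed and
\[
  q:=\frac p{p-1},\qquad \kappa:=\frac q{q+2}=\frac p{3p-2}.
\]
The notation $A\lesssim B$ means $A\le CB$ with $C$ depending only on $p$. Spaces are real unless stated otherwise, and $L_p$ is taken over an arbitrary measure.

\subsection{Other related work}

For general normed spaces, Milman and Wolfson~\cite{MW} showed that Euclidean distance of order $\sqrt n$ forces copies of $\ell_1^k$ with $k\to\infty$. Elton~\cite{Elton} found an $\ell_1$ subsystem of proportional size in any normalized system whose Rademacher average has maximal order. Gluskin, Tomczak-Jaegermann and Tzafriri~\cite{GTT} studied copies of $\ell_p^k$ in subspaces of $\ell_p^N$ of small codimension. We refer to~\cite{JSsurvey} for a survey of the area.

Several of our tools have well-known precedents. Extending the noise operator on the cube to a complex parameter goes back to Beckner~\cite{Beckner} and Weissler~\cite{Weissler}, and is central to Pisier's theorem on $K$-convexity~\cite{Pisier}. Mendel and Naor~\cite{MN} and Eskenazis and Ivanisvili~\cite{EI} combined it with complex analysis to study functions without low-degree Walsh coefficients. Section~3 uses an argument of this kind, with the $L_p$ norm of a convolution in place of a contraction estimate. The hashing in Section~4 is the usual random construction of an unbalanced expander. Section~6 relies on a form of Bourgain's selection theorem for $\Lambda(q)$ sets~\cite{Bourgain}, which Talagrand~\cite{TalSections} extended to smooth norms.

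\section{Preliminaries}

We write $\ip fg=\int fg$, with counting measure on finite sets, and $\one_A$ for the indicator of $A$.

\subsection{$L_p$ seminorms and sparsification}

An \textit{$L_p$ seminorm} on $\R^N$ is a function $\nu(f)=\|Tf\|_p$, where $T:\R^N\to L_p$ is linear. If $\nu_1,\nu_2$ are $L_p$ seminorms, then so is $(\nu_1^p+\nu_2^p)^{1/p}$. We may also let $T$ take values in a complex $L_p$ space, because $|z|^p$ is a constant multiple of $\int_0^{2\pi}|\mathrm{Re}(e^{\ii\phi}z)|^p\,d\phi$.

If $\sigma_1,\dots,\sigma_k$ are independent random signs or standard Gaussians and $x_1,\dots,x_k\in L_p$, then Jensen's inequality gives
\begin{equation}\label{eq:type}
  \E\Big\|\sum_j\sigma_jx_j\Big\|_p^p\le\int\Big(\sum_jx_j^2\Big)^{p/2}\le\sum_j\|x_j\|_p^p .
\end{equation}

We need the sparsification theorem of Bourgain, Lindenstrauss and Milman. Talagrand~\cite{TalEmbed} improved the logarithmic factor, but its size plays no role here.

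\begin{theorem}[\cite{BLM}]\label{thm:blm}
For every $L_p$ seminorm $\nu$ on $\R^n$ there are $N\lesssim n\log^3(2n)$ and a linear map $T:\R^n\to\R^N$ such that $\frac12\nu(y)\le\|Ty\|_p\le\nu(y)$ for all $y$.
\end{theorem}

\subsection{Euclidean distance and disjoint pieces}

The next two lemmas are standard; compare~\cite{JS,BT}. The second is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:disjoint}
Let $x_1,\dots,x_k\in L_p$ satisfy $\sum_j\|x_j\|_p^p\le k$ and $\int(\sum_jx_j^2)^{p/2}\ge\beta k$. Then there are disjoint sets $A_1,\dots,A_k$ with
\[
  \sum_j\|x_j\one_{A_j}\|_p^p\ge\beta^{2/(2-p)}k .
\]
\end{lemma}

\begin{proof}
Since $\sum_jx_j^2\le\max_j|x_j|^{2-p}\sum_j|x_j|^p$, H\"older's inequality gives
\[
  \beta k\le\Big(\int\max_j|x_j|^p\Big)^{1-p/2}k^{p/2}.
\]
Let $A_j$ be the set where $j$ is the first index attaining the maximum.
\end{proof}

\begin{lemma}\label{lem:peaks}
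For every $\alpha>0$ there is $c_0=c_0(p,\alpha)>0$ with the following property. If $X\subset L_p$ has dimension $n$ and $d(X,\ell_2^n)\ge\alpha n^{1/p-1/2}$, then for some $m\ge c_0n$ there are unit vectors $f_1,\dots,f_m\in X$ and disjointly supported unit vectors $g_1,\dots,g_m\in L_q$ with $\ip{f_i}{g_i}\ge c_0$ for all $i$.
\end{lemma}

For disjointly supported $g_i$ in the unit ball of $L_q$, H\"older's inequality on each support gives
\begin{equation}\label{eq:disjoint}
  \sum_i|\ip f{g_i}|^p\le\|f\|_p^p\qquad\text{for all }f\in L_p .
\end{equation}

\subsection{Upper estimates and restricted invertibility}

For $x_1,\dots,x_k\in L_p$, the best constant in the upper estimate is
\[
  U(x_1,\dots,x_k):=\sup_{\|a\|_p\le1}\Big\|\sum_ja_jx_j\Big\|_p
  =\sup_{\|g\|_q\le1}\Big(\sum_j|\ip{x_j}g|^q\Big)^{1/q}.
\]
In low dimension, an upper estimate forces most of the vectors to be short.

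\begin{lemma}\label{lem:lowdim}
If $y_1,\dots,y_k\in\ell_p^D$ and $U(y_1,\dots,y_k)\le1$, then $\sum_j\|y_j\|_p\le k^{1/p}\sqrt D$.
\end{lemma}

\begin{proof}
Let $\sigma\in\{-1,1\}^D$ be uniform. Since $q\ge2$ and $\|\sigma\|_q^q=D$,
\[
  \sum_j\|y_j\|_2^q\le\E\sum_j|\ip{y_j}\sigma|^q\le D .
\]
Hence $\sum_j\|y_j\|_p\le D^{1/p-1/2}\sum_j\|y_j\|_2\le D^{1/p-1/2}k^{1/p}D^{1/q}$.
\end{proof}

In the other direction, independent vectors with small marginals satisfy an upper estimate. This is a variant of the selection theorems in~\cite{Bourgain,TalSections}. Appendix~\ref{app} proves the exact form that we use.

\begin{proposition}\label{prop:selection}
Let $u_1,\dots,u_k$ be independent random vectors, each taking finitely many values in the unit ball of $L_p$. Suppose that
\[
  \E\exp\big(k^{1/q}|\ip{u_j}g|\big)\le B\qquad\text{for all $j$ and all }\|g\|_q\le1 .
\]
Then for every $\tau>0$, we have $U(u_1,\dots,u_k)\le C(p,B,\tau)$ with probability at least $1-\tau$.
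\end{proposition}

The last tool is the restricted invertibility theorem of Bourgain and Tzafriri.

\begin{theorem}[\cite{BT}]\label{thm:bt}
For every $B\ge1$ there is $c=c(p,B)>0$ such that every $k\times k$ matrix with unit diagonal and norm at most $B$ on $\ell_p^k$ has an invertible principal submatrix of size at least $ck$ whose inverse has $\ell_p$ operator norm at most $2$.
\end{theorem}

\section{A section radius bound on the discrete cube}

Let $N=2^r$, and identify $\R^N$ with the real functions on $\{0,1\}^r$. Addition is modulo $2$, $|y|$ is the Hamming weight, and $(b*f)(x):=\sum_yb(x+y)f(y)$. To $f\in\R^N$ and $x\in\{0,1\}^r$ we attach the polynomial
\[
  P_{f,x}(z):=\sum_yf(y)\,z^{|x+y|},\qquad z\in\mathbb C,
\]
so that $P_{f,x}(0)=f(x)$. For $t\in(0,1)$, let $\Gamma_t$ be the curve
\[
  z(\phi):=\frac{te^{\ii\phi}+t^{p-1}e^{-\ii\phi}}{1+t^p},\qquad\phi\in[0,2\pi).
\]
It is an ellipse centered at $0$ with semiaxes $(t^{p-1}\pm t)/(1+t^p)$, and both are positive because $p<2$. For $z=z(\phi)\in\Gamma_t$, define
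\[
  b_z(y):=(1+t^p)^{-r/p}(te^{\ii\phi})^{|y|}.
\]
We first bound $P_{f,x}$ on the whole ellipse.

\begin{lemma}\label{lem:ellipse}
For $z\in\Gamma_t$, we have $\|b_z\|_p=1$ and $|P_{f,x}(z)|\le\|b_z*f\|_p$.
\end{lemma}

\begin{proof}
Put $a_z(y):=(1+t^p)^{-r/q}(t^{p-1}e^{-\ii\phi})^{|y|}$. Since $(p-1)q=p$, the binomial theorem gives $\|a_z\|_q=\|b_z\|_p=1$. For $r=1$,
\[
  a_z(0)b_z(0)+a_z(1)b_z(1)=1,\qquad a_z(0)b_z(1)+a_z(1)b_z(0)=z .
\]
Both functions are products over the coordinates, so $(a_z*b_z)(y)=z^{|y|}$ for every $r$. Thus $P_{f,x}(z)=(a_z*(b_z*f))(x)$, and H\"older's inequality applies.
\end{proof}

Near $z=1$, a few Walsh coefficients of $f$ control the polynomial.

\begin{lemma}\label{lem:near-one}
For every $\eps\in(0,1)$ there is $\rho>0$ such that, for every $r$, there is a nonempty set $W\subseteq\{-1,1\}^N$ with $|W|\le N^\eps$ and
\[
  |P_{f,x}(z)|\le N^{\eps/3}\max_{\chi\in W}|\ip f\chi|+\frac{\|f\|_\infty}N
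\]
for all $f$, all $x$ and all $|z-1|\le2\rho$.
\end{lemma}

\begin{proof}
Choose $\beta\in(0,1/2)$ with binary entropy at most $\eps$. Then choose $\rho\in(0,1)$ with $8\rho^\beta\le1/2$ and $1+2\rho\le2^{\eps/3}$. For $S\subseteq[r]$ let $\chi_S(y):=\prod_{i\in S}(-1)^{y_i}$, and put $W:=\{\chi_S:|S|\le\beta r\}$. The choice of $\beta$ gives $|W|\le N^\eps$.

Write $z=1-2w$, so that $|w|\le\rho$. Expanding $z^{|x+y|}=\prod_i\big(1-w+w(-1)^{x_i+y_i}\big)$ gives
\[
  P_{f,x}(z)=\sum_{S\subseteq[r]}w^{|S|}(1-w)^{r-|S|}\chi_S(x)\ip f{\chi_S}.
\]
The absolute values of the coefficients sum to $(|w|+|1-w|)^r\le(1+2\rho)^r\le N^{\eps/3}$, which handles the terms with $|S|\le\beta r$. There are at most $2^r$ other terms, each of modulus at most $\rho^{\beta r}\cdot2^r\cdot2^r\|f\|_\infty$. Together they contribute at most $(8\rho^\beta)^r\|f\|_\infty\le\|f\|_\infty/N$.
\end{proof}

\begin{theorem}\label{thm:cube}
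For every $\eps\in(0,1)$ there is $\delta_0\in(0,\eps)$ such that the following holds for all large $N=2^r$. There are an $L_p$ seminorm $\nu_0$ on $\R^N$ with $\nu_0(e_x)=1$ for all $x$, and a nonempty set $W\subseteq\{-1,1\}^N$ with $|W|\le N^\eps$, such that
\[
  \|f\|_\infty\le N^{-\delta_0}\nu_0(f)+N^\eps\max_{\chi\in W}|\ip f\chi|\qquad\text{for all }f\in\R^N .
\]
\end{theorem}

\begin{proof}
Take $\rho$ and $W$ from Lemma~\ref{lem:near-one}. Since $z(0)\to1$ as $t\to1$, we may fix $t$ with $|z(0)-1|\le\rho$. Let $\omega$ be the harmonic measure on $\Gamma_t$ seen from $0$. It is a probability measure without atoms that gives positive mass to every arc. Choose a closed arc $J\subset\Gamma_t$ inside the disc $|z-1|\le2\rho$ with $\theta:=\omega(J)\in(0,1/2]$. Note that $\theta$ depends only on $p$ and $\eps$. Define
\[
  \nu_0(f):=\Big(\int_{\Gamma_t}\|b_z*f\|_p^p\,d\omega(z)\Big)^{1/p}.
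\]
This is an $L_p$ seminorm, and $\nu_0(e_x)=1$ by Lemma~\ref{lem:ellipse}.

Let $f\ne0$, choose $x$ with $|f(x)|=\|f\|_\infty$, and put $P:=P_{f,x}$. By Lemma~\ref{lem:ellipse}, $\int|P|\,d\omega\le\nu_0(f)$. Subharmonicity of $\ln|P|$, followed by Jensen's inequality on $\Gamma_t\setminus J$, gives
\[
  \ln|P(0)|\le\int\ln|P|\,d\omega\le\theta\ln\max_J|P|+(1-\theta)\ln\big(2\nu_0(f)\big).
\]
For $a,b\ge0$ and $\lambda\ge1$, we have $a^\theta b^{1-\theta}=(\lambda^{1-\theta}a)^\theta(\lambda^{-\theta}b)^{1-\theta}\le\lambda a+\lambda^{-\theta}b$. Taking $\lambda=N^{\eps/3}$ and using Lemma~\ref{lem:near-one} on $J$, we obtain
\[
  \|f\|_\infty\le N^{2\eps/3}\max_{\chi\in W}|\ip f\chi|+N^{\eps/3-1}\|f\|_\infty+2N^{-\eps\theta/3}\nu_0(f).
\]
For large $N$ the middle term is at most $\|f\|_\infty/2$, and the claim follows with $\delta_0:=\eps\theta/4$.
\end{proof}

\section{From one coordinate to sparse sets}

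In Sections 4 and 5, we fix $\eps\in(0,1)$ and take $\delta_0$ from Theorem~\ref{thm:cube}. ``Large'' means larger than a constant depending on $p$ and $\eps$. To control $s$ coordinates at once, we hash them into different cells.

\begin{lemma}\label{lem:hash}
Let $1\le s\le N=2^r$. There are $r+2$ maps $\pi:[N]\to[16s]$ such that every $A\subseteq[N]$ with $|A|\le s$ splits into at most $r+1$ parts, on each of which one of the maps is injective.
\end{lemma}

\begin{proof}
Let $\pi$ be uniformly random and let $|A|=a\in[1,s]$. Reveal $\pi$ on $A$ one point at a time. Each point repeats an earlier value with conditional probability at most $1/16$. Therefore $|\pi(A)|<a/2$ has probability at most $2^a16^{-a/2}=2^{-a}$. For $r+2$ independent maps, the probability that this happens for some $A$ and all the maps is at most $\sum_{a\ge1}N^a2^{-a(r+2)}<1$.

We can thus fix maps such that, for every $A$ with $|A|\le s$, one of them is injective on at least half of $A$. Remove that part and repeat. After $r+1$ steps nothing is left.
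\end{proof}

\begin{proposition}\label{prop:sparse}
Let $N=2^r$ be large and $1\le s\le N$. There are an $L_p$ seminorm $\nu$ on $\R^N$ with $\nu(e_x)=1$ for all $x$, and a linear map $H:\R^N\to\R^{D_0}$ with $D_0\le sN^{2\eps}$, such that $\|Hf\|_p\le\nu(f)$ and
\[
  \|f\one_A\|_p\le N^{-\delta_0/2}\nu(f)+N^{3\eps}\|Hf\|_p
\]
for all $f\in\R^N$ and all $A\subseteq[N]$ with $|A|\le s$.
\end{proposition}

\begin{proof}
Put $R:=r+2$. Let $\mathcal C$ be the list of the $16sR$ cells $\pi^{-1}(b)$ of the maps in Lemma~\ref{lem:hash}, so that each point lies in exactly $R$ cells. With $\nu_0$ and $W$ from Theorem~\ref{thm:cube}, define
\begin{align*}
  Hf&:=(2R|W|)^{-1/p}\big(\ip{f\one_C}\chi\big)_{C\in\mathcal C,\,\chi\in W},\\
  \nu(f)^p&:=\frac1{2R}\sum_{C\in\mathcal C}\nu_0(f\one_C)^p+\|Hf\|_p^p .
\end{align*}
Then $\nu(e_x)^p=\frac12+\frac12$, and $D_0=16sR|W|\le sN^{2\eps}$.

Suppose that one of the maps is injective on $A'$. Then the points of $A'$ lie in distinct cells of that map. Theorem~\ref{thm:cube}, applied to each $f\one_C$, gives
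\[
  \|f\one_{A'}\|_p\le\Big(\sum_{C\in\mathcal C}\|f\one_C\|_\infty^p\Big)^{1/p}
  \le N^{-\delta_0}(2R)^{1/p}\nu(f)+N^\eps(2R|W|)^{1/p}\|Hf\|_p .
\]
Sum over the at most $r+1$ parts of $A$, and use $|W|\le N^\eps$ and $r=\log_2N$.
\end{proof}

Proposition~\ref{prop:sparse} controls the original coordinates, but not those of the $L_p$ space that defines $\nu$. We therefore apply it again to the new coordinates. The gain $N^{-\delta_0/2}$ lets us give each round a polynomially smaller weight, so a bounded number of rounds is enough.

\begin{theorem}\label{thm:space}
Let $n$ be large, let $N$ be the least power of two with $N\ge n\log^4n$, and let $1\le s\le N$. There are an $n$-dimensional subspace $X\subseteq\ell_p^M$ with $M\le N^{1+\eps}$, and a linear contraction $S:X\to\ell_p^D$ with $D\le sN^{3\eps}$, such that
\[
  d(X,\ell_2^n)\ge(1-3N^{-\delta_0/8})\,n^{1/p-1/2}
\]
and, for all $x\in X$ and all $A\subseteq[M]$ with $|A|\le s$,
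\begin{equation}\label{eq:key}
  \|x\one_A\|_p\le N^{-\delta_0/5}\|x\|_p+N^{4\eps}\|Sx\|_p .
\end{equation}
\end{theorem}

\begin{proof}
Put $\eta:=N^{-\delta_0/4}$ and $G:=\lceil8/\delta_0\rceil$, and take $\nu$ and $H$ from Proposition~\ref{prop:sparse}. We construct $T_0,\dots,T_G:\R^n\to\R^N$, starting from the coordinate inclusion $T_0$.

If $\Sigma$ is a diagonal matrix of independent random signs, then \eqref{eq:type} and $\nu(e_x)=1$ give $\E\nu(\Sigma f)^p\le\|f\|_p^p$. So, given $T_j$, we can fix a diagonal sign matrix $\Sigma_j$ with
\[
  \sum_{i=1}^n\nu(\Sigma_jT_je_i)^p\le\sum_{i=1}^n\|T_je_i\|_p^p .
\]
By Theorem~\ref{thm:blm} and the choice of $N$, there is $T_{j+1}:\R^n\to\R^N$ with
\begin{equation}\label{eq:round}
  \tfrac\eta2\,\nu(\Sigma_jT_jy)\le\|T_{j+1}y\|_p\le\eta\,\nu(\Sigma_jT_jy)\qquad\text{for all }y\in\R^n .
\end{equation}
By induction,
\begin{equation}\label{eq:decay}
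  \sum_{i=1}^n\|T_je_i\|_p^p\le\eta^{jp}n .
\end{equation}
Let $X$ consist of the vectors $x=(T_0y,\dots,T_Gy)$ with $y\in\R^n$. Define
\[
  Sx:=(S_0x,\dots,S_{G-1}x),\qquad S_jx:=\tfrac\eta2H\Sigma_jT_jy .
\]
Then $M=(G+1)N\le N^{1+\eps}$ and $D=GD_0\le sN^{3\eps}$. By \eqref{eq:round}, $\|S_jx\|_p\le\|T_{j+1}y\|_p$, so $S$ is a contraction.

To prove \eqref{eq:key}, let $A_j$ be the part of $A$ in the $j$th block. For $j<G$, apply Proposition~\ref{prop:sparse} to $\Sigma_jT_jy$. Since $N^{-\delta_0/2}=\eta^2$, \eqref{eq:round} gives
\[
  \|(T_jy)\one_{A_j}\|_p\le2\eta\|T_{j+1}y\|_p+2\eta^{-1}N^{3\eps}\|S_jx\|_p .
\]
For the last block, H\"older's inequality and \eqref{eq:decay} give
\[
  \|T_Gy\|_p\le\eta^Gn^{1/p}\|y\|_q\le\|x\|_p/N,
\]
because $\eta^G\le N^{-2}$ and $\|y\|_q\le\|y\|_p\le\|x\|_p$. Summing over the blocks,
\[
  \|x\one_A\|_p\le(2G\eta+N^{-1})\|x\|_p+2G\eta^{-1}N^{3\eps}\|Sx\|_p .
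\]
This implies \eqref{eq:key} for large $n$, as $\delta_0<\eps$.

It remains to bound the distance. Put $x_i:=(T_0e_i,\dots,T_Ge_i)$. The numbers $\|x_i\|_p^p-1$ are nonnegative, and by \eqref{eq:decay} their sum is at most $2\eta n$. Hence $I:=\{i:\|x_i\|_p\le1+\sqrt\eta\}$ has at least $(1-2\sqrt\eta)n$ elements. Let $|\cdot|$ be a Euclidean norm on $X$ with $|x|\le\|x\|_p\le\Delta|x|$. Looking at the block $T_0$ for the first inequality, and averaging over signs, we get
\[
  |I|^{2/p}\le\E\Big\|\sum_{i\in I}\sigma_ix_i\Big\|_p^2\le\Delta^2\sum_{i\in I}|x_i|^2\le\Delta^2|I|(1+\sqrt\eta)^2 .
\]
Thus $\Delta\ge(1-3\sqrt\eta)\,n^{1/p-1/2}$.
\end{proof}

\section{From sparse sets to a dimension bound}

A basis of $\ell_p^k$ inside $X$ has large disjoint pieces. Few of these pieces can use more than $s$ coordinates, and the map $S$ controls the others.

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
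Take $X$ and $S$ from Theorem~\ref{thm:space} with $s:=\lceil N^{2/(q+2)}\rceil$, and put
\[
  \delta:=\frac{(2-p)\,\delta_0}{12p}.
\]
Since $\delta<\delta_0/12$, we have $d(X,\ell_2^n)\ge(1-n^{-\delta})n^{1/p-1/2}$ for large $n$.

Suppose that $x_1,\dots,x_k\in X$ satisfy
\[
  n^{-\delta}\|a\|_p\le\Big\|\sum_ja_jx_j\Big\|_p\le\|a\|_p\qquad\text{for all }a\in\R^k .
\]
By \eqref{eq:type}, Lemma~\ref{lem:disjoint} applies with $\beta=n^{-\delta p}$. As $\|x_j\|_p\le1$, it gives disjoint sets $A_j\subseteq[M]$ with
\[
  \sum_j\|x_j\one_{A_j}\|_p\ge\sum_j\|x_j\one_{A_j}\|_p^p\ge n^{-\delta_0/6}k\ge3N^{-\delta_0/5}k .
\]
At most $M/s$ of the sets have more than $s$ elements, and each of those contributes at most $1$ to the left side. To the others we apply \eqref{eq:key}. Since $S$ is a contraction, $U(Sx_1,\dots,Sx_k)\le1$, so Lemma~\ref{lem:lowdim} yields
\[
  3N^{-\delta_0/5}k\le\frac Ms+N^{-\delta_0/5}k+N^{4\eps}k^{1/p}\sqrt D .
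\]
Thus the first or the last term on the right is at least $N^{-\delta_0/5}k\ge N^{-\eps}k$. In the first case,
\[
  k\le N^{1+2\eps}/s\le N^{\kappa+2\eps}.
\]
In the second case,
\[
  k^{1/q}\le N^{5\eps}\sqrt{sN^{3\eps}}\le N^{1/(q+2)+7\eps}.
\]
Either way $k\le N^{\kappa+7q\eps}$, which is at most $n^{\kappa+8q\eps}$ for large $n$. Since $\eps$ was arbitrary, this proves the claim.
\end{proof}

\section{Finding $\ell_p$ sections in any extremal subspace}

We turn to part (b). Let $f_1,\dots,f_m$, $g_1,\dots,g_m$ and $c_0$ be given by Lemma~\ref{lem:peaks}. We will remove the $s$ worst directions from the system $(f_i)$. The cost is measured by the following weighted H\"older inequality.

\begin{lemma}\label{lem:holder}
Let $Q$ be an orthogonal projection on $\R^m$ and put $w_i:=\|Qe_i\|_2$. Then, for every $a\in\R^m$,
\[
  \|Qa\|_2^p\le\sum_iw_i^{2-p}|a_i|^p .
\]
\end{lemma}

\begin{proof}
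Put $b:=Qa$, so that $|b_i|=|\ip b{Qe_i}|\le w_i\|b\|_2$. Summing only over $i$ with $w_i>0$,
\[
  \|b\|_2^2=\sum_ia_ib_i\le\Big(\sum_iw_i^{2-p}|a_i|^p\Big)^{1/p}\Big(\sum_iw_i^{2-q}|b_i|^q\Big)^{1/q}.
\]
The last factor is at most $\|b\|_2$, because $w_i^{2-q}|b_i|^q\le\|b\|_2^{q-2}b_i^2$.
\end{proof}

\begin{proposition}\label{prop:correction}
For every integer $s\in[1,m]$ there are $h_1,\dots,h_m\in X$ such that
\begin{enumerate}
\item[(i)] $\int(\sum_ih_i^2)^{p/2}\le m^{p/2}s^{1-p/2}$;
\item[(ii)] $\sum_i\ip{f_i-h_i}g^2\le ms^{-2/q}$ whenever $\|g\|_q\le1$;
\item[(iii)] $\sum_i|\ip{h_i}{g_i}|\le\sqrt{ms}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Define $F:\ell_2^m\to X$ by $Fe_i=f_i$. Choose $y_1,\dots,y_s$ in turn, with $y_j$ maximizing $\|Fy\|_p$ among the unit vectors orthogonal to $y_1,\dots,y_{j-1}$. Let $Q$ be the orthogonal projection onto their span, and put $h_i:=FQe_i$.

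At a point of the measure space, let $a\in\R^m$ be the vector of values of the $f_i$. At that point, $\sum_ih_i^2=\|Qa\|_2^2=\sum_j(Fy_j)^2$. Integrating Lemma~\ref{lem:holder} and using $\sum_iw_i^2=s$ gives
\[
  \int\Big(\sum_ih_i^2\Big)^{p/2}\le\sum_iw_i^{2-p}\le m^{p/2}s^{1-p/2},
\]
which is (i). The numbers $\|Fy_j\|_p$ are nonincreasing, so
\[
  s\|Fy_s\|_p^p\le\int\sum_j|Fy_j|^p\le s^{1-p/2}\int\Big(\sum_j(Fy_j)^2\Big)^{p/2}\le s^{2-p}m^{p/2}.
\]
Hence $\|F(I-Q)\|\le\|Fy_s\|_p\le\sqrt m\,s^{-1/q}$, and (ii) follows by duality. Finally, \eqref{eq:disjoint} gives $\sum_i\ip{f_j}{g_i}^2\le1$ for every $j$, so $\sum_i\|F^*g_i\|_2^2\le m$. Since $|\ip{h_i}{g_i}|\le w_i\|F^*g_i\|_2$, the Cauchy--Schwarz inequality gives (iii).
\end{proof}

By (i), $\sum_i\|h_i\|_p^p\le m^{1-p/2}\int(\sum_ih_i^2)^{p/2}\le ms^{1-p/2}$. Therefore the set
\[
  \Omega:=\{i\in[m]:\|h_i\|_p\le4s^{1/p-1/2}\}
\]
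has at least $3m/4$ elements.

\begin{lemma}\label{lem:block}
Let $i_1,\dots,i_s$ be uniform in $\Omega$ and let $\sigma_1,\dots,\sigma_s$ be random signs, all independent. Then
\[
  u:=s^{-1/p}\sum_{l=1}^s\sigma_l(f_{i_l}-h_{i_l})
\]
satisfies $\E\|u\|_p^p\le3^p$, and $\E\exp(\sqrt s\,|\ip ug|)\le2e^6$ whenever $\|g\|_q\le1$.
\end{lemma}

\begin{proof}
By \eqref{eq:type}, $\E\|\sum_l\sigma_lf_{i_l}\|_p^p\le s$. By Jensen's inequality and (i),
\[
  \E\Big\|\sum_l\sigma_lh_{i_l}\Big\|_p^p\le\int\Big(\frac s{|\Omega|}\sum_ih_i^2\Big)^{p/2}\le2s .
\]
The triangle inequality gives the first bound.

For the second, write $\sqrt s\,\ip ug=\sum_l\xi_l$ with $\xi_l:=s^{1/2-1/p}\sigma_l\ip{f_{i_l}-h_{i_l}}g$. These variables are independent and symmetric, and $|\xi_l|\le5$ by the definition of $\Omega$. By (ii),
\[
  \sum_l\E\xi_l^2\le s^{2-2/p}\cdot\frac{ms^{-2/q}}{|\Omega|}\le2 .
\]
Since $\cosh x\le1+3x^2$ for $|x|\le5$, we get $\E\exp(\pm\sum_l\xi_l)=\prod_l\E\cosh\xi_l\le e^6$.
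\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
We may assume that $n$, and hence $m$, is large in terms of $p$ and $\alpha$, since otherwise a one-dimensional subspace will do. Put
\[
  s:=\lceil m^{2/(q+2)}\rceil,\qquad k:=\Big\lfloor\frac m{4s}\Big\rfloor .
\]
Then $k\gtrsim m^\kappa$ and $k^{1/q}\le\sqrt s$. Let $u_1,\dots,u_k$ be independent copies of the vector in Lemma~\ref{lem:block}, built from indices $i_{jl}$ and signs $\sigma_{jl}$. Call a pair $(j,l)$ \textit{isolated} if $i_{jl}$ differs from the other $ks-1$ indices, and define
\[
  v_j:=s^{-1/q}\sum_{l\,:\,(j,l)\text{ isolated}}\sigma_{jl}\,g_{i_{jl}} .
\]
The $v_j$ are disjointly supported and lie in the unit ball of $L_q$.

Given $i_{jl}$, the pair $(j,l)$ is isolated with probability $(1-1/|\Omega|)^{ks-1}\ge1/2$. Averaging over the signs removes the cross terms in $\ip{u_j}{v_j}$. So, by (iii) and for large $m$,
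\begin{align*}
  \E\ip{u_j}{v_j}&=\Big(1-\frac1{|\Omega|}\Big)^{ks-1}\frac1{|\Omega|}\sum_{i\in\Omega}\ip{f_i-h_i}{g_i}\\
  &\ge\frac12\Big(c_0-\frac43\sqrt{\frac sm}\Big)\ge\frac{c_0}4 .
\end{align*}
Choose $T\ge1$ with $3^pT^{1-p}\le c_0/8$. Put $\tilde u_j:=u_j/T$ if $\|u_j\|_p\le T$, and $\tilde u_j:=0$ otherwise. Lemma~\ref{lem:block} gives $\E\big[\|u_j\|_p\one_{\{\|u_j\|_p>T\}}\big]\le c_0/8$, and so
\[
  \E\ip{\tilde u_j}{v_j}\ge c_1:=\frac{c_0}{8T}.
\]
The average $\frac1k\sum_j\ip{\tilde u_j}{v_j}$ never exceeds $1$, so it is at least $c_1/2$ with probability at least $c_1/2$. Since $k^{1/q}\le\sqrt s$, Proposition~\ref{prop:selection} applies to the $\tilde u_j$ with $B=2e^6$ and $\tau=c_1/4$. We can therefore fix an outcome in which the average is at least $c_1/2$ and $U(\tilde u_1,\dots,\tilde u_k)\le C_1$, where $C_1=C_1(p,\alpha)$. In this outcome, the set $J:=\{j:\ip{\tilde u_j}{v_j}\ge c_1/4\}$ has at least $c_1k/4$ elements.

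Define $\Phi:\ell_p^J\to X$ and $V:L_p\to\ell_p^J$ by
\[
  \Phi e_j:=\tilde u_j,\qquad (Vf)_j:=\frac{\ip f{v_j}}{\ip{\tilde u_j}{v_j}} .
\]
Then $\|\Phi\|\le C_1$, $\|V\|\le4/c_1$ by \eqref{eq:disjoint}, and $V\Phi$ has unit diagonal. By Theorem~\ref{thm:bt}, after replacing $J$ by a subset of proportional size, $V\Phi$ is invertible and $\|(V\Phi)^{-1}\|\le2$. Let $E\subseteq X$ be the range of $\Phi$. Then $d(E,\ell_p^{|J|})\le8C_1/c_1$, and $\Phi(V\Phi)^{-1}V$ is a projection from $L_p$ onto $E$ of norm at most $8C_1/c_1$. Finally, $m\ge c_0n$ gives $\dim E=|J|\ge c(p,\alpha)\,n^\kappa$.
\end{proof}

\section{Open problems}

Two questions remain. The first is whether the factor $n^\eps$ in Theorem~\ref{thm:main}(a) is needed when the distortion is bounded.

\begin{question}
Are there $n$-dimensional subspaces $X_n\subset L_p$ with $d(X_n,\ell_2^n)\gtrsim n^{1/p-1/2}$ in which every $K$-isomorphic copy of $\ell_p^k$ has $k\le C(p,K)\,n^{p/(3p-2)}$?
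\end{question}

Our obstruction concerns upper estimates and does not apply to quotients. In view of~\cite{STV}, the question of Johnson and Schechtman may still have a positive answer in the following form.

\begin{question}
Let $X\subset L_p$ have dimension $n$ and $d(X,\ell_2^n)\ge\alpha n^{1/p-1/2}$. Does $X$ have a quotient that is $C(p,\alpha)$-isomorphic to $\ell_p^k$ with $k\ge c(p,\alpha)\,n$?
\end{question}

\appendix

\section{Proofs of the preliminary estimates}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:peaks}]
By Kwapie\'n's theorem~\cite{Kwapien}, $d(X,\ell_2^n)$ is at most the product of the Gaussian type $2$ and cotype $2$ constants of $X$. The cotype $2$ constant of $L_p$ is bounded. By a theorem of Tomczak-Jaegermann~\cite{TJ}, the type $2$ constant of an $n$-dimensional space is attained on $n$ vectors, up to a universal factor. Hence there are $x_1,\dots,x_n\in X$ with $\sum_i\|x_i\|_p^2=n$ and
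\[
  \Big(\E\Big\|\sum_i\gamma_ix_i\Big\|_p^2\Big)^{1/2}\gtrsim\alpha n^{1/p},
\]
where the $\gamma_i$ are independent standard Gaussians. Equivalence of Gaussian moments and \eqref{eq:type} give $\int(\sum_ix_i^2)^{p/2}\gtrsim\alpha^pn$. Also $\sum_i\|x_i\|_p^p\le n$. By Lemma~\ref{lem:disjoint}, there are disjoint sets $A_i$ with $\sum_i\|x_i\one_{A_i}\|_p^p\ge2cn$, where $c=c(p,\alpha)>0$.

Let $I$ be the set of $i$ with $x_i\ne0$ and $\|x_i\one_{A_i}\|_p^p\ge c\|x_i\|_p^p$. The other indices contribute at most $cn$, so
\[
  cn\le\sum_{i\in I}\|x_i\|_p^p\le|I|^{1-p/2}n^{p/2}.
\]
Thus $|I|\ge c^{2/(2-p)}n$. For $i\in I$, take $f_i:=x_i/\|x_i\|_p$, and let $g_i$ be the norming functional of $f_i\one_{A_i}$. It is supported on $A_i$, and $\ip{f_i}{g_i}\ge c^{1/p}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:selection}]
Let $l$ range over the integers $l\ge0$ with $2^{lq}\le k$, and put
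\[
  t_l:=2^{-l},\qquad n_l:=t_l^{-q},\qquad R_l:=k^{1/q}t_l\ge1,\qquad \gamma_l:=(t_l/4)^{q-1}.
\]
For $w\in L_p$ write $w^*:=\operatorname{sign}(w)|w|^{p-1}\in L_q$. We first approximate an arbitrary functional by one with a short description, using the update rule of the $p$-norm perceptron~\cite{GLS}. We then take a union bound over the descriptions.

\medskip\noindent\textit{Step 1: approximation.}
Fix $u_1,\dots,u_k$ and $g$ with $\|g\|_q\le1$, and put $\Psi(w):=\frac1p\|w\|_p^p-\ip wg$. Then $\Psi(0)=0$, and $\Psi\ge-1$ by Young's inequality. If $\Psi(w)\le0$, then $\|w^*\|_q=\|w\|_p^{p-1}\le2$. The function $a\mapsto\operatorname{sign}(a)|a|^{p-1}$ is $(p-1)$-H\"older with constant $2$, and integrating this bound gives
\[
  \Psi(w+v)\le\Psi(w)+\ip v{w^*-g}+2\|v\|_p^p .
\]

Start from $w=0$ and go through the levels $l=0,1,\dots$ in order. At level $l$, as long as there are an index $j$ and a sign $\sigma$ with $\sigma\ip{u_j}{g-w^*}\ge t_l$, replace $w$ by $w+\sigma\gamma_lu_j$. Since $\gamma_l^{p-1}=t_l/4$, each such step lowers $\Psi$ by at least $\gamma_lt_l/2\ge(t_l/4)^q$. So the numbers $N_l$ of steps at the various levels satisfy
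\begin{equation}\label{eq:steps}
  \sum_lN_lt_l^q\le4^q .
\end{equation}
Let $w_l$ be the vector at the end of level $l$. Then $\|w_l^*\|_q\le2$, and $|\ip{u_j}{g-w_l^*}|<t_l$ for all $j$. Moreover $w_l=\sum_jc_ju_j$, where $c$ has at most $N_0+\dots+N_l$ nonzero entries and belongs to the deterministic set
\[
  \mathcal D_l:=\Big\{\sum_{i\le l}\gamma_iz_i\;:\;z_i\in\mathbb Z^k,\ \|z_i\|_1\le4^qn_i\Big\}.
\]
For an integer $a\ge1$, at most $\binom{2k+a}a\le(e(2k+a)/a)^a$ points of $\mathbb Z^k$ have $\ell_1$ norm at most $a$. Since $k/n_i=R_i^q$, $n_i=2^{-q(l-i)}n_l$ and $R_i=2^{l-i}R_l$, it follows that
\begin{equation}\label{eq:count}
  \ln|\mathcal D_l|\lesssim\sum_{i\le l}n_i\ln(eR_i)\lesssim n_l\ln(eR_l).
\end{equation}

\medskip\noindent\textit{Step 2: the union bound.}
Fix $l$ and $c\in\mathcal D_l$, and put $w:=\sum_jc_ju_j$. If $\|w^*\|_q\le2$, let $Z_{l,c}$ be the number of $j$ with $c_j=0$ and $|\ip{u_j}{w^*}|>t_l$. Otherwise put $Z_{l,c}:=0$.

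Condition on the $u_j$ with $c_j\ne0$, which determines $w$. The remaining indices are then counted independently, each with probability at most $Be^{-R_l/2}$. Since $k=n_lR_l^q$,
\[
  \E e^{R_lZ_{l,c}/4}\le\exp\big(Bke^{-R_l/4}\big)\le\exp(C_pBn_l),
\]
where $C_p:=\sup_{R\ge1}R^qe^{-R/4}$. By Markov's inequality and \eqref{eq:count}, if $K$ is large in terms of $p$ and $B$, then
\begin{equation}\label{eq:good}
  Z_{l,c}\le Kn_l\,\frac{\ln(eR_l)}{R_l}\qquad\text{for all }c\in\mathcal D_l,
\end{equation}
except with probability $e^{-Kn_l/8}$. Choose $K=K(p,B,\tau)$ so that also $\sum_le^{-Kn_l/8}\le\tau$.

\medskip\noindent\textit{Step 3: summing the levels.}
Suppose that \eqref{eq:good} holds for every $l$, and let $\|g\|_q\le1$. If $|\ip{u_j}g|>2t_l$, then $|\ip{u_j}{w_l^*}|>t_l$. So the number $M_l$ of such $j$ satisfies
\[
  M_l\le N_0+\dots+N_l+Kn_l\,\frac{\ln(eR_l)}{R_l}.
\]
Every $|\ip{u_j}g|$ is at most $1$. At the last level $t_l^q<2^q/k$, so the indices not counted there contribute at most $4^q$ to $\sum_j|\ip{u_j}g|^q$. Therefore
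\[
  \sum_j|\ip{u_j}g|^q\le4^q+4^q\sum_lM_lt_l^q
  \lesssim1+\sum_lN_lt_l^q+K\sum_l\frac{\ln(eR_l)}{R_l}.
\]
The first sum on the right is bounded by \eqref{eq:steps}. The second is bounded because the $R_l\ge1$ form a geometric sequence. Hence $U(u_1,\dots,u_k)^q\lesssim1+K$.
\end{proof}

\end{document}
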